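\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{The pushed-pulled transition in a time-random medium\\ has infinite order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the transition between pulled and pushed fronts for monostable reaction-diffusion equations whose nonlinear part is random in time. In a homogeneous medium, the speed leaves its linear value quadratically, and the critical ``pushmi-pullyu'' front has the delay $\frac12\log t$. We prove that bounded i.i.d.\ noise, however weak, destroys both features. The excess speed vanishes faster than every power of the distance to the threshold, and the critical front has the Bramson delay $\frac32\log t$ in probability. The proof rests on a deterministic estimate that holds for arbitrary time dependence and does not distinguish pushed from pulled fronts: the response of the front to an earlier perturbation is comparable to $e^{-D}$, where $D$ is the lag of a front restarted from a step at the time of the perturbation. We also obtain an algebraic rate of convergence in shape, uniformly over time-dependent monostable nonlinearities.
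\end{abstract}

\section{Introduction}

This paper is about the fronts generated by
\begin{equation}\label{rde}
u_t=u_{xx}+f(t,u),\qquad t>0,\ x\in\R,
\end{equation}
where $f$ is monostable and piecewise continuous in $t$. Precisely, we assume that, for some $K$,
\begin{equation}\label{f}
f(t,u)=u(1-u)r(t,u),\qquad r(t,0)=1,\qquad r\ge 1/K,\qquad \|r(t,\cdot)\|_{C^4([0,1])}\le K.
\end{equation}
The linearization at $u=0$ is then independent of time and spreads with speed $2$. What varies is the behavior at positive densities, such as the strength of an Allee effect. We denote by $m_s(t)$ the point at which the solution with $u(s,x)=\one(x<0)$ equals $1/2$ at time $t$, and set $m=m_0$. The question is when, and by how much, the nonlinearity makes $m(t)$ outrun the linear prediction.

\subsection*{The transition in a homogeneous medium}

The standard example is the Hadeler-Rothe nonlinearity $f(u)=u(1-u)(1+2\chi u)$. Its spreading speed is $c_*=2$ for $0\le\chi\le1$ and $c_*=\sqrt\chi+1/\sqrt\chi$ for $\chi\ge1$ \cite{HR}. Hence,
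\begin{equation}\label{quad}
c_*(\chi)-2\sim\tfrac14(\chi-1)^2\qquad\text{as }\chi\downarrow1.
\end{equation}
Avery, Holzer and Scheel \cite{AHS} showed that this quadratic law is generic, even for systems. The front location distinguishes three regimes \cite{Br,Ro,Gi,AHR2}:
\begin{equation}\label{three}
m(t)=O(1)+\begin{cases}
2t-\frac32\log t,&\chi<1\quad\text{(pulled)},\\
2t-\frac12\log t,&\chi=1\quad\text{(pushmi-pullyu)},\\
c_*t,&\chi>1\quad\text{(pushed)}.
\end{cases}
\end{equation}
Derrida \cite{De} computed the crossover between them in a solvable model.

An, Henderson and Ryzhik \cite{AHR3} found one mechanism behind the convergence to a traveling wave in all three regimes: the rate is set by the distance between the front and a slower ``phantom front.'' Their proof, and its extension to nonlinear advection in \cite{Pa}, uses a shape defect function built from the traveling wave, under sign conditions on the wave profile.

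\subsubsection*{Random media and pinning}

In time-dependent media, Fisher-KPP fronts are well studied, see \cite{NR,MM}, and critical generalized waves exist in great generality \cite{Na}. We know of no result on the nature of the pushed-pulled transition in a random medium.

We will relate this question to the wetting of a disordered wall, that is, to the pinning model with return kernel $n^{-3/2}$. There, disorder is marginally relevant, as predicted in \cite{DHV} and proved in \cite{GLT}. The smoothing inequality of \cite{GT} gives a quadratic upper bound on the free energy, of the same order as \eqref{quad}. Tang and Chat\'e \cite{TC} and Derrida and Retaux \cite{DR} predicted that strong disorder produces a transition of infinite order. Transitions of infinite order have been established for a recursive model \cite{CDDHLS} and, by Lacoin \cite{La}, for directed polymers.

\subsubsection*{An informal statement of the results}

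Suppose that the coefficient $\chi$ is multiplied, on each unit time interval, by an independent random factor. There is still a threshold $\chi_c$ between the linear and nonlinear speeds. We prove that, for noise of any positive variance,
\[
c_*(\chi)-2=O\big((\chi-\chi_c)^k\big)\ \text{ for every }k,
\qquad m(t)=2t-\big(\tfrac32+o(1)\big)\log t\ \text{ at }\chi=\chi_c,
\]
the latter in probability. Thus neither \eqref{quad} nor the middle line of \eqref{three} survives.

The main work is deterministic, and it carries the principle of \cite{AHR3} to a setting with no traveling wave. Replace the solution at time $s$ by a step at $m(s)$. The restarted front has lost the leading edge, and it lags behind the true one by
\[
D(s,t)=m(t)-m(s)-m_s(t).
\]
It plays the role of the phantom front. We show that a small perturbation made near the front at time $s$ moves the front at time $t$ by its size times a factor comparable to
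\begin{equation}\label{eD}
e^{-D(s,t)}.
\end{equation}
The constants depend only on $K$. It follows that $e^{m(t)-2t}$ satisfies, up to constants, the identities of a pinning partition function, although \eqref{rde} has no superposition principle.

\subsubsection*{Organization of the paper}

Section~\ref{s.HR} states the main result for the Hadeler-Rothe family. Section~\ref{s.resp} makes \eqref{eD} precise and deduces the main result from it. The response estimate is proved in Section~\ref{s.proof}, except for an oscillation bound, which is proved in Section~\ref{s.osc}. Section~\ref{s.gen} treats general random nonlinearities.

The letters $C,c,N$ denote positive constants that may change from line to line. They depend only on $K$ and, in the probabilistic arguments, on the law of the noise and the fixed exponents. We write $a\asymp b$ if $c\le a/b\le C$.

\section{The transition for the random Hadeler-Rothe nonlinearities}\label{s.HR}

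Let $\omega_0,\omega_1,\dots$ be i.i.d.\ random variables with values in $[\omega_-,\omega_+]\subset(0,\infty)$. For $\chi\ge0$, set
\begin{equation}\label{HR}
f(t,u)=u(1-u)(1+2a_ku),\qquad a_k=\chi\omega_k,\qquad k\le t<k+1.
\end{equation}

\subsection{The main result}

\begin{thm}\label{t.main}
Assume that $\operatorname{Var}\omega_0>0$. Then $m(t)/t$ converges almost surely to a deterministic speed $c_*(\chi)$. There is $\chi_c\in[1/\omega_+,1/\omega_-]$ such that $c_*=2$ for $\chi\le\chi_c$ and $c_*>2$ for $\chi>\chi_c$. Moreover:
\begin{itemize}
\item[(i)] For every $k$, we have $(\chi-\chi_c)^{-k}(c_*(\chi)-2)\to0$ as $\chi\downarrow\chi_c$.
\item[(ii)] For every $\chi\le\chi_c$,
\[
\frac{m(t)-2t}{\log t}\to-\frac32\qquad\text{in probability, as }t\to\infty.
\]
\item[(iii)] At $\chi=\chi_c$,
\[
\lim_{x\to\infty}\frac1x\log\Pb\Big(\sup_{t\ge0}\,(m(t)-2t)\ge x\Big)=-\frac23,
\qquad \limsup_{t\to\infty}\frac{m(t)-2t}{\log t}=0\quad\text{a.s.}
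\]
\end{itemize}
\end{thm}

\subsection{Discussion of the proof}

Informally, a rare favorable stretch of the medium advances the front by $x$ with probability $e^{-\gamma_*x}$. The waiting time for it is $e^{\gamma_*x}$, and the Bramson delay accumulated while waiting is $\frac32\gamma_*x$. The two balance when $\gamma_*=2/3$. We prove that the threshold is always determined by this balance. The critical front then looks pulled most of the time, and it depends on the medium through very few time intervals. This is why raising $\chi$ has so little effect.

The probabilistic argument borrows from the theory of disordered polymers. We use the rare stretches of \cite{GT}, the fractional moment criterion of \cite{DGLT}, and a differential inequality of the type in \cite{AN}. The idea of deriving smoothness from the critical tail exponent of the running maximum comes from \cite{JL,La}. We give all these arguments in full, because our renewal relations hold only up to constants and there is no annealed model to compare with.

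To prove \eqref{eD}, we take the level sets of $u$ as the unknowns, much as Benguria and Depassier \cite{BD} did for traveling waves. In these variables, the second variation of the exponential of the front location has the simple form \eqref{second} below. It is a Dirichlet energy, weighted by a factor that is small far ahead of the front. We show that little of this energy is spent near the front. The restarted front therefore contributes almost linearly to the true one.

\subsection{Sharpness of Theorem~\ref{t.main}}

By \eqref{quad} and \eqref{three}, the assumption $\operatorname{Var}\omega_0>0$ is necessary. By (iii), the convergence in (ii) is not almost sure at $\chi_c$. We do not determine the exact size of $c_*-2$. The analogy with \cite{DR} suggests $\exp(-C/\sqrt{\chi-\chi_c})$, and we leave this open.

\section{Estimates on the response of the front}\label{s.resp}

From now on we work in the frame moving with speed $2$:
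\begin{equation}\label{mov}
u_t=u_{xx}+2u_x+f(t,u).
\end{equation}
If $u(t,\cdot)$ decreases from $1$ to $0$, we define the level $z$ and the functions $h$, $q$ and $X$ by
\[
u=\frac1{1+e^z},\qquad x=z+h(t,z),\qquad q=1+h_z,\qquad X(t)=h(t,0).
\]
Thus $u(t,X(t))=1/2$. We call a profile \emph{admissible} if
\[
\frac1K\le q\le1+\frac K{1+z_+}\qquad\text{and}\qquad\|q\|_{C^3(\R)}\le K.
\]
We call it \emph{steep} if, in addition, $h(z)\le h(0)+K-z/K$ for $z\ge0$. The profile $(1+e^{2x})^{-1}$ is steep.

\begin{lem}\label{l.basic}
Assume \eqref{f}, and let $u(s,\cdot)$ be admissible.
\begin{itemize}
\item[(i)] The profiles $u(t,\cdot)$, $t\ge s$, are admissible with a constant that depends only on $K$. Moreover, $|h_t|\le C$ and $\int e^xu^2(t,x)\,dx\asymp e^{X(t)}$.
\item[(ii)] We have $X(t)-X(s)\ge m_s(t)-2(t-s)-C$. If $u(s,\cdot)$ is steep, then also $X(t)-X(s)\le m_s(t)-2(t-s)+C$.
\end{itemize}
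\end{lem}

We use Bramson's theorem in the form of \cite{HNRR}. Suppose that $f\in C^2$ is autonomous, $f(0)=f(1)=0$, $f'(0)=1$, $f'(1)<0$, and $0<f(u)\le u$ on $(0,1)$. Then the front of a solution to \eqref{rde} with data $\theta\one(x<0)$, $0<\theta\le1$, is at $2t-\frac32\log t+O(1)$. This applies to $\underline f=u(1-u)e^{-(K^2+1)u}$, which lies below every $f$ in \eqref{f}. Hence, admissible solutions satisfy
\begin{equation}\label{bram}
X(t)\ge X(s)-\tfrac32\log(1+t-s)-C,\qquad t\ge s.
\end{equation}

Let $u_s$ be the solution with $u_s(s,x)=(1+e^{2x})^{-1}$, and put
\[
Z_{s,t}=c_0\int e^xu_s^2(t,x)\,dx.
\]
If the constant $c_0$ is small enough, Lemma~\ref{l.basic} and \eqref{bram} give
\begin{equation}\label{Z}
Z_{s,t}\asymp e^{m_s(t)-2(t-s)},\qquad Z_{s,t'}\ge Z_{s,t}Z_{t,t'},\qquad Z_{s,t}\ge c(1+t-s)^{-3/2}
\end{equation}
for $s\le t\le t'$. Since $|h_t|\le C$, steep data remain steep for a bounded time. Therefore, moving $s$ or $t$ by at most one changes $Z_{s,t}$ by a bounded factor.

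A variation $\delta u$ of a solution gives a solution $\zeta=e^x\delta u$ of
\begin{equation}\label{lin}
\zeta_t=\zeta_{xx}+V\zeta,\qquad V=f_u(t,u)-1.
\end{equation}
Fix a final time $L$ and let
\begin{equation}\label{adj}
-\psi_t=\psi_{xx}+V\psi,\qquad\psi(L,\cdot)=2u(L,\cdot).
\end{equation}
The variation of $\int e^xu^2(L,x)\,dx$ equals $\int\zeta\psi\,dx$, evaluated at any time. So $\psi$ is the response of the front, and the following is the precise form of \eqref{eD}.

\begin{thm}\label{t.resp}
Assume \eqref{f}, and let $u(0,\cdot)$ be admissible. For all $0\le t\le L$ and $y\in\R$,
\[
ce^{-C|y|}Z_{t,L}\le\psi(t,X(t)+y)\le Cw(y)Z_{t,L},\qquad w(y)=(1+y_+)^N+e^{-y/2}.
\]
\end{thm}

Its proof also yields a convergence rate. The exponent is not optimal, but no structure beyond \eqref{f} is required.

\begin{thm}\label{t.rate}
Assume \eqref{f}. There is $\alpha=\alpha(K)>0$ such that any two solutions with admissible initial data satisfy
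\[
\|u_1(t,\cdot+X_1(t))-u_2(t,\cdot+X_2(t))\|_{L^\infty}\le Ct^{-\alpha}.
\]
\end{thm}

\subsection{Deducing Theorem~\ref{t.main} from Theorem~\ref{t.resp}}\label{s.deduce}

Let $f$ be given by \eqref{HR}, with $\chi$ in a bounded set, and write $Z_n=Z_{0,n}$. Note that $Z_{i,j}$ depends only on $a_i,\dots,a_{j-1}$.

\subsubsection*{The renewal structure}

\begin{lem}\label{l.renew}
For integers $0\le k<n$,
\begin{equation}\label{der}
\frac{\partial Z_n}{\partial a_k}\asymp Z_kZ_{k+1,n},
\end{equation}
and, for $0\le k\le n$,
\begin{equation}\label{ren}
Z_n\asymp\sum_{i=0}^k\sum_{j=k}^nZ_i\,(1+j-i)^{-3/2}Z_{j,n}.
\end{equation}
\end{lem}

\begin{proof}
By Duhamel's formula, with $u=u_0$ and $L=n$,
\[
\frac{\partial Z_n}{\partial a_k}=2c_0\int_k^{k+1}\!\!\int e^xu^2(1-u)\psi\,dx\,dt.
\]
Admissibility gives $e^xu^2\le Ce^{X(t)}\min(e^y,e^{-cy})$, where $y=x-X(t)$. Thus \eqref{der} follows from Theorem~\ref{t.resp}. It holds for every bounded nonnegative sequence $(a_k)$.

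Let $Y_{k,j}$ be the value of $Z_j$ when $a_k,a_{k+1},\dots$ are replaced by zero. Start from $Y_{k,n}$ and restore $a_{n-1},\dots,a_k$, in this order. By \eqref{der}, restoring $a_j$ adds an amount comparable to $a_jY_{k,j}Z_{j+1,n}$. We only use the lemma for $\chi\ge1/\omega_+$, where $a_j\ge c$, and we understand \eqref{ren} in that range. We get $Z_n\asymp\sum_{j=k}^nY_{k,j}Z_{j,n}$. Next, start from $Y_{0,j}\asymp(1+j)^{-3/2}$, which is Bramson's theorem, and restore $a_0,\dots,a_{k-1}$. In the same way, $Y_{k,j}\asymp\sum_{i=0}^kZ_i(1+j-i)^{-3/2}$.
\end{proof}

By \eqref{Z} and Kingman's theorem, the speed exists and
\begin{equation}\label{king}
c_*-2=\lim_n\frac1n\E\log Z_n=\sup_n\frac1n\E\log Z_n\ge0.
\end{equation}
By \eqref{Z} and \eqref{der}, $0\le\partial_\chi\log Z_n\le Cn$, so $c_*$ is continuous and nondecreasing. Comparison with constant coefficients gives $\chi_c\in[1/\omega_+,1/\omega_-]$, and $c_*(\chi_c)=2$.

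\subsubsection*{Fractional moments}

For $0<\gamma\le1$, set $S_L(\gamma)=\sum_{n=0}^L\E Z_n^\gamma$. First, we claim that
\begin{equation}\label{finite}
c_*-2\le\frac1{\gamma L}\log\big(CL\,S_L(\gamma)\big).
\end{equation}
Fix a multiple $n$ of $L$ and let $\bar Z_k=\max_{k\le j\le n}Z_{j,n}$. Applying \eqref{ren} at the time $k+L$ gives
\[
\bar Z_k\le C\bar Z_{k+L}\sum_{k\le i\le i'\le k+L}Z_{i,i'}.
\]
Iterate, take logarithms, and use Jensen's inequality and the subadditivity of $x\mapsto x^\gamma$. This proves \eqref{finite}.

Second, since $Z_n\ge cZ_kZ_{k+1,n}$ and $\gamma\le1$, \eqref{der} gives $\partial_\chi Z_n^\gamma\le C\sum_k(Z_kZ_{k+1,n})^\gamma$. By independence,
\begin{equation}\label{ode}
\partial_\chi S_L(\gamma)\le CS_L(\gamma)^2.
\end{equation}

Now take $\chi=\chi_c$. Then $S_\infty(\gamma)=\infty$. Otherwise, by \eqref{ode}, $S_\infty(\gamma)$ would be finite for some $\chi>\chi_c$, which contradicts \eqref{finite}. For $\gamma>2/3$, raising \eqref{ren} to the power $\gamma$ and summing over $k\le n\le L$ gives
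\[
S_L(\gamma)\le S_k(\gamma)+CS_L(\gamma)\sum_{i=0}^k(1+k-i)^{1-3\gamma/2}\,\E Z_i^\gamma.
\]
Letting $L\to\infty$, we see that the last sum is at least $c$ for every $k$. Summation over $k$ yields
\begin{equation}\label{lower}
S_L(\gamma)\ge cL^{3\gamma/2-1},\qquad 2/3<\gamma\le1.
\end{equation}

\subsubsection*{The tail exponent at the threshold}

We keep $\chi=\chi_c$. Let $\pi(x)=\Pb(Z_n\ge e^x\text{ for some }n)$. Stopping at the first such $n$ and using \eqref{Z}, we get $\pi(x+x')\ge\pi(x)\pi(x')$. By Fekete's lemma, the limit $\gamma_*=-\lim_{x\to\infty}x^{-1}\log\pi(x)$ exists in $[0,\infty]$, and
\begin{equation}\label{tail}
\pi(x)\le e^{-\gamma_*x},\qquad x>0.
\end{equation}

\begin{lem}\label{l.gamma}
We have $\gamma_*=2/3$, and $S_L(\gamma)\le L^{1-3\gamma/2+o(1)}$ for each $\gamma<2/3$.
\end{lem}

\begin{proof}
\emph{Step 1: $\gamma_*<2$.} This is where the variance of the noise enters. By \eqref{der}, the derivative of $\E[Z_n\mid a_0,\dots,a_k]$ in $a_k$ is at least $cZ_k\E Z_{n-k-1}$. The martingale decomposition of the variance gives
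\[
\E Z_n^2\ge c\sum_{k<n}\E Z_k^2\,(\E Z_{n-k-1})^2.
\]
The series $\sum(\E Z_j)^2$ diverges, since otherwise $S_L(1)=o(\sqrt L)$, contrary to \eqref{lower}. Hence, for some $J$ and all $n\ge J$, we have $\E Z_n^2\ge2\min_{n-J\le k<n}\E Z_k^2$. Therefore $\E Z_n^2>1$ for some $n$, and then $\E Z_n^\gamma>1$ for some $\gamma<2$. By \eqref{Z}, $\E\sup_jZ_j^\gamma=\infty$. By \eqref{tail}, $\gamma_*\le\gamma$.

\emph{Step 2: $\gamma_*>0$.} Given $\gamma>\gamma_*$, choose $x_0>0$ and $n_0$ with $\Pb(\max_{n\le n_0}Z_n\ge e^{x_0})\ge e^{-\gamma x_0}$. For $M=e^{kx_0}$ and $d=kn_0$, the events $E_n=\{\max_{j\le d}Z_{n,n+j}\ge M\}$ have a probability $p$ that satisfies
\begin{equation}\label{rare}
M^{-\gamma}\le p\le M^{-\gamma_*}.
\end{equation}
If $\gamma_*=0$, take $\gamma=1/10$ and $n=d\lceil M^\gamma\rceil$. With probability at least $1/2$, one of $E_0,E_d,\dots,E_{n-d}$ occurs. By \eqref{Z}, $\E\log Z_n\ge\frac12\log M-3\log n-C$, which is positive for large $k$. This contradicts \eqref{king}.

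\emph{Step 3: a bound on the number of good times.} Given $L$, choose $M\ge L^{1/\gamma_*}$ in \eqref{rare} as small as possible, so that $p\le1/L$. Fix $A>0$ and a residue class modulo $d$ in $\{0,\dots,L\}$. For $n$ in this class, consider the event that $Z_n\ge A$ and that $n$ is the last element of the class for which $E_n$ occurs. These events are disjoint, and each implies that some $Z_j\ge AM$. By independence, their probabilities are at least $\frac14p\,\Pb(Z_n\ge A)$. Thus $\sum_{n\le L}\Pb(Z_n\ge A)\le4dp^{-1}(AM)^{-\gamma_*}$. Since $\gamma>\gamma_*$ is arbitrary,
\begin{equation}\label{count}
\sum_{n=0}^L\Pb(Z_n\ge A)\le L^{o(1)}A^{-\gamma_*},\qquad\text{uniformly in }A>0.
\end{equation}

\emph{Step 4: conclusion.} Taking $A=cL^{-3/2}$ and using \eqref{Z}, we find $\gamma_*\ge2/3$. The left side of \eqref{count} is also at most $L+1$, so integration in $A$ gives
\[
S_L(\gamma)\le L^{1-\gamma/\gamma_*+o(1)},\qquad\gamma<\gamma_*.
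\]
Compare this with \eqref{lower}. If $\gamma_*>1$, the choice $\gamma=1$ gives $\gamma_*\ge2$, contrary to Step 1. If $2/3<\gamma_*\le1$, letting $\gamma\uparrow\gamma_*$ gives $3\gamma_*/2\le1$, again a contradiction.
\end{proof}

\subsubsection*{The proof of Theorem~\ref{t.main}}

(i) Fix $\eps>0$. By Lemma~\ref{l.gamma}, there is $\gamma<2/3$ such that $S_L(\gamma)\le L^\eps$ at $\chi_c$ for large $L$. By \eqref{ode}, $S_L(\gamma)\le2L^\eps$ when $0\le\chi-\chi_c\le cL^{-\eps}$. We use \eqref{finite} with the largest such $L$ and obtain
\[
c_*(\chi)-2\le C(\chi-\chi_c)^{1/\eps}\,|\log(\chi-\chi_c)|.
\]

(ii) The lower bound is in \eqref{Z}. By comparison, it suffices to prove the upper bound at $\chi_c$. Raise \eqref{ren} to a power $\gamma<2/3$ and sum over $0\le k\le n$. Each pair $(i,j)$ occurs $1+j-i$ times, so
\[
n\,\E Z_n^\gamma\le Cn^{1-3\gamma/2}S_n(\gamma)^2\le n^{3(1-3\gamma/2)+o(1)}.
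\]
Markov's inequality, with $\gamma$ close to $2/3$, gives $\Pb(Z_n\ge n^{-3/2+\eps})\to0$.

(iii) The first statement is $\gamma_*=2/3$. It implies that $m(t)-2t$ is almost surely bounded above. Take $M\asymp L^{3/2-\eps}$ in \eqref{rare}, with $\gamma$ so close to $2/3$ that $p\ge L^{-1+\eps/3}$ for large $L$. Outside an event of probability $\exp(-L^{\eps/4})$, some $E_n$ with $L\le n\le2L-d$ occurs. Then \eqref{Z} gives $Z_j\ge cL^{-\eps}$ for some $j\in[L,2L]$. The Borel-Cantelli lemma finishes the proof. \qed

\section{The proof of Theorem~\ref{t.resp}}\label{s.proof}

In this section and the next, $f$ is any nonlinearity satisfying \eqref{f}.

\subsection{Steepness bounds: the proof of Lemma~\ref{l.basic}(i)}

The function $z(t,x)$ solves $z_t=z_{xx}+2z_x-(1-2u)z_x^2-r$. In the variables $(t,z)$, this reads
\begin{equation}\label{heq}
h_t=\mathcal N[q]-2,\qquad q_t=\partial_z\mathcal N[q],\qquad \mathcal N[q]=\frac{q_z}{q^2}+\frac{1-2u}q+rq.
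\end{equation}
For a constant $q$, we have $\partial_z\mathcal N=u(1-u)(2/q-r_uq)$, so small constants are subsolutions. For $q=Ae^{Bu}$,
\[
\partial_z\mathcal N=-u(1-u)\big[(r_u+Br)q+O(B^2/A)\big],
\]
which is negative if $B=K^2+1$ and $A$ is large. For $q=1+A/y$, with $y=z-z_*>0$ and $A\ge4$,
\[
\partial_z\mathcal N\le\frac{2A}{(y+A)^3}-\frac{A^2(2y+A)}{y^2(y+A)^2}+Ce^{-z}(q+|q_z|)
\le\frac A{y^2}\Big(Ce^{-z_*-y}(1+y)^2-\frac1{2(1+y)}\Big),
\]
which is negative for large $z_*$. The comparison principle gives $c\le q\le1+C/(1+z_+)$. Thus $z_x=1/q$ is bounded, and parabolic regularity for $z$ bounds the higher derivatives. The remaining claims follow from \eqref{heq} and from $h(t,z)\le X(t)+N\log(1+z)$ for $z\ge0$. \qed

\medskip
Note that $z\asymp x-X(t)$. The function
\[
g=-e^xu_x=e^h(1-u)^2/q
\]
is a positive solution of \eqref{lin}, with $|g_x|\le Cg$ and
\begin{equation}\label{g}
ce^{X(t)-C|z|}\le g\le C\min\big(e^x,(1+z_+)^Ne^{X(t)}\big).
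\end{equation}
Moreover, for every $B$ and $t\ge s$, with $\tau=2+t-s$,
\begin{equation}\label{glow}
g(t,x)\ge c_B\,\tau^{-N}e^{X(s)}\qquad\text{if }-B\le z\le B\sqrt\tau,
\end{equation}
where $N$ does not depend on $B$. Indeed, \eqref{heq} gives $h_t\ge h_{zz}/q^2+h_z^2/q-C/\tau$ for $z\ge\log\tau$. Regard $q$ as a given coefficient. Then $X(s)-N\log\tau-Az^2/\tau-C$ is a subsolution if first $A$, and then $N$ and $C$, are large. By \eqref{bram} and $h_z\ge-1$, it lies below $h$ at $t=s$ and for $0\le z\le\log\tau$. This proves \eqref{glow}.

If $\zeta$ solves \eqref{lin}, then $\phi=\zeta/g$ solves
\begin{equation}\label{L}
\cL\phi:=\phi_t-\phi_{xx}-2\frac{g_x}g\phi_x=0.
\end{equation}
This equation preserves monotonicity in $x$. We write $\phi[t,z]$ for the value of $\phi$ at time $t$ and level $z$. The following bound is proved in Section~\ref{s.osc}, using only the estimates above.

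\begin{prop}\label{p.osc}
There is $\alpha>0$ such that every solution $0\le\phi\le1$ of \eqref{L} on $[0,t]$, $t\ge1$, satisfies
\[
\osc_{|z|\le2t^{1/4}}\phi[t,z]\le Ct^{-\alpha}.
\]
If $\phi$ is nonincreasing in $x$, then also $\phi[t,0]\le\phi[s,0]+Cs^{-\alpha}$ for $1\le s\le t$.
\end{prop}

\subsection{Two barriers: the proof of Lemma~\ref{l.basic}(ii)}

Normalize $s=0$ and $X(0)=0$. For $\kappa\ge3$, let $\tau=t+4\kappa$ and
\[
\rho=e^{\min(x,0)/2}\big(\max(x,(4\kappa+5)\sqrt\tau)-\sqrt\tau\big)^{-\kappa},
\qquad\tilde\rho=(x_+^2+8\kappa\tau)^\kappa.
\]
Let $\mathcal P=\partial_t-\partial_x^2-\tilde V$, where $\tilde V$ is any potential such that
\begin{equation}\label{V}
|\tilde V|\le Ce^{-cz_+},\qquad\tilde V\le-1/2\ \text{ for }z\le-C.
\end{equation}
The potential $V$ is an example. We claim that, for large $B$, with $\Sigma_B=\{-B\le z\le B\sqrt\tau\}$,
\begin{equation}\label{bar}
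\mathcal P\rho\ge-C_\kappa\tau^{-\kappa/2}\one_{\Sigma_B},\qquad
\mathcal P\tilde\rho\ge-C_\kappa\tau^{2\kappa}\one_{\Sigma_B}.
\end{equation}
The corners of $\rho$ are concave, so they have the right sign. If $z>B\sqrt\tau$, then $(4\kappa+5)\sqrt\tau<x\le Cz^2$, by \eqref{bram} and $|X'|\le C$. There,
\[
\rho_t-\rho_{xx}\ge\frac{\kappa\rho}{4x\sqrt\tau},\qquad
\tilde\rho_t-\tilde\rho_{xx}\ge\frac{4\kappa^2\tilde\rho}{x_+^2+8\kappa\tau},
\]
and these terms dominate the potential. If $z<-B$, we use $\tilde V\le-1/2$, together with $\rho_t-\rho_{xx}\ge-\frac38\rho$ and $\tilde\rho_t\ge\tilde\rho_{xx}$, which hold everywhere. In $\Sigma_B$, we use $\rho\le\tau^{-\kappa/2}$ and $\tilde\rho\le C_\kappa\tau^{2\kappa}$. This proves \eqref{bar}.

Following \cite{FM}, consider
\[
u^\pm=u(t,x\mp b(t))\pm\eps e^{-x}\rho,\qquad b'=\tau^{-2},\quad b(0)=0.
\]
Where $0<u^\pm<1$, let $\tilde V+1$ be the difference quotient of $f$ between $u(t,x\mp b)$ and $u^\pm$. It satisfies \eqref{V}. Indeed, $e^{-x}\rho\le Ce^{X(t)-x}$ by \eqref{bram}, and a difference quotient with one endpoint close to $1$ is at most $1/2$. Take $\kappa=2N+4$, with $N$ from \eqref{glow}. For small $\eps$,
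\[
\pm e^x\big(u^\pm_t-u^\pm_{xx}-2u^\pm_x-f(t,u^\pm)\big)\ge c\tau^{-2}g+\eps\mathcal P\rho\ge0.
\]
Thus $\min(u^+,1)$ is a supersolution and $\max(u^-,0)$ is a subsolution. The first equals $1$ for $x\le-C$ at $t=0$, and it is below $1/2$ at $X(t)+C$. For small $\eps$, the second exceeds $1/2$ at a point within a bounded distance of $X(t)$. If the data are steep, it vanishes for $x\ge C$ at $t=0$. Comparison with translates of the step solution proves Lemma~\ref{l.basic}(ii). \qed

\medskip
By \eqref{glow} and \eqref{bar}, $\tilde\rho+C\tau^{2\kappa+N+1}g$ is a supersolution of \eqref{lin}. Hence, for solutions of \eqref{lin},
\begin{equation}\label{crude}
0\le\zeta(0,\cdot)\le(1+z_+)^\kappa e^{X(0)}\quad\Longrightarrow\quad
\zeta\le C_\kappa(2+t+z_+)^{N_\kappa}\big(e^{X(0)}+g\big).
\end{equation}

\subsection{The second variation}\label{s.second}

Let $\nu=\frac12\inf q(0,\cdot)$ and $\beta(z)=(1+e^z)^{-\nu}$. For $\lambda\ge0$, let $u^\lambda$ be the solution with
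\[
h^\lambda(0,z)=h(0,z)+\log(1+\lambda\beta(z)).
\]
These data are admissible uniformly in $\lambda$. As $\lambda\to\infty$, the function $h^\lambda(0,\cdot)-\log\lambda$ decreases to the steep profile $h(0,\cdot)+\log\beta$. In this subsection, $z$, $g$, $V$, $X$ and $\psi$ refer to $u^\lambda$.

Put $\varrho(z)=2e^{2z}/(1+e^z)^3$. For $z_1\ge0$, define
\[
\cZ(\lambda)=\int e^{h^\lambda(L,z)}\varrho(z-z_1)\,dz.
\]
Let $\psi$ solve the equation in \eqref{adj} with $\psi(L,\cdot)=\varrho(z-z_1)/(1-u)^2$, and let $d\mu_t=g\psi\,dx$. Then $d\mu_L=e^{h}\varrho(z-z_1)dz$. When $z_1=0$, we recover $\cZ=\int e^xu^2dx$ and \eqref{adj}.

We have, uniformly in $z_1$ and $L$,
\begin{equation}\label{logd}
|\psi_x|\le C\psi.
\end{equation}
Indeed, $p=\psi_x/\psi$ is uniformly bounded at $t=L$ and solves $-p_t=p_{xx}+2pp_x+V_x$. Since $|V_x|+|u_t|+|u_{xx}|\le C|u_x|$, the functions $A(1+u)$ and $-A(2-u)$ are upper and lower barriers for large $A$: the term $2pp_x$ is of size $A^2|u_x|$ and has the right sign.

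Let $\phi=\lambda\partial_\lambda h^\lambda$ and $\phi_2=(\lambda\partial_\lambda)^2h^\lambda$, with the derivatives taken at fixed $z$. As $g\phi=e^x\lambda\partial_\lambda u^\lambda$, we have $\cL\phi=0$. Initially, $\phi=\lambda\beta/(1+\lambda\beta)$ and $\phi_2=\phi-\phi^2$. Hence, $0<\phi<1$, $\phi$ decreases in $x$, and $|\phi_x|+|\phi_{xx}|\le C$. For $\lambda\ge1$, \eqref{crude} gives
\begin{equation}\label{near1}
(1-\phi)g\le C\lambda^{-1}(2+t+z_+)^N\big(e^{X(0)}+g\big).
\end{equation}
We use the identity $\frac d{dt}\int\Phi\,d\mu_t=\int\cL\Phi\,d\mu_t$. It shows that
\[
\Pi:=\lambda\cZ'(\lambda)=\int\phi\,d\mu_t\qquad\text{for every }t.
\]
Since $\cL\phi^2=-2\phi_x^2$, it also gives
\begin{equation}\label{energy}
2\int_0^L\!\!\int\phi_x^2\,d\mu_t\,dt\le\int\phi^2d\mu_0\le\min(1,\lambda)\Pi.
\end{equation}

\begin{lem}\label{l.second}
We have
\begin{equation}\label{second}
\lambda^2\cZ''(\lambda)=2\int_0^L\!\!\int\phi_x^2\,g\,\psi_x\,dx\,dt.
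\end{equation}
\end{lem}

\begin{proof}
Use $(t,u)$ as the independent variables, and let $P=-u_x=-1/x_u$. Then \eqref{mov} becomes $x_t=P_u-fx_u-2$, and $\lambda\partial_\lambda P=P^2\phi_u$. Differentiating once gives $\phi_t=(P^2\phi_u)_u-f\phi_u$, which is \eqref{L}. Differentiating again gives
\[
\cL\phi_2=2(P^3\phi_u^2)_u=-\frac2P(P\phi_x^2)_x.
\]
Since $d\mu_t=Pe^x\psi\,dx$, and $g\psi$ decays exponentially as $|x|\to\infty$, an integration by parts yields $\int\cL\phi_2\,d\mu_t=2\int\phi_x^2g(\psi+\psi_x)dx$. Therefore,
\[
\frac d{dt}\int(\phi_2+\phi^2-\phi)\,d\mu_t=2\int\phi_x^2g\psi_x\,dx.
\]
The integral on the left vanishes at $t=0$ and equals $\lambda^2\cZ''$ at $t=L$.
\end{proof}

A first consequence of \eqref{logd}, \eqref{energy} and \eqref{second} is
\begin{equation}\label{rough}
|(\log\cZ')'|\le C\min(1,1/\lambda).
\end{equation}
Our goal is to make the right side integrable.

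\subsection{Bounds on the adjoint solution}

\begin{lem}\label{l.adj}
Let $u$ be admissible, let $\psi$ solve \eqref{adj}, and set $\Psi(t)=\psi(t,X(t))$ and $y=x-X(t)$. For $0\le s\le t\le L$,
\begin{align}
\psi(t,x)&\le Cw(y)\Psi(t),\label{a1}\\
e^{X(t)}\Psi(t)&\le C(2+t-s)^Ne^{X(s)}\Psi(s),\label{a2}\\
|\psi_x(t,x)|&\le Cy^{-1/4}\psi(t,x)+Ce^{-c\sqrt y}\Psi(t)\qquad\text{if }y\ge1.\label{a3}
\end{align}
\end{lem}

\begin{proof}
\emph{Step 1: a polynomial lower bound.} Let $\phi^0=\partial_\lambda h^\lambda|_{\lambda=0}$. It solves \eqref{L} with data $\beta$. We claim that
\begin{equation}\label{phi0}
\phi^0[t,z]\ge c_B(2+t)^{-N}\qquad\text{for }z\le B\sqrt{2+t},
\end{equation}
with $N$ independent of $B$. This is clear for bounded $t$. For large $t$, we use Section~\ref{s.second} with final time $t$ and $z_1=2B\sqrt{2+t}$. By \eqref{near1} and \eqref{glow}, $\phi[t,z_1]\ge1/2$ for $\lambda=C_Bt^N$. Thus $\lambda\cZ'(\lambda)\ge ce^{h(t,z_1)}$, and \eqref{rough} gives $\cZ'(0)\ge c\lambda^{-C}e^{h(t,z_1)}$. On the other hand, $\phi^0\le1$ is decreasing, $h_z\ge-1$, and $\varrho\le2\min(e^{2z},e^{-z})$. Hence,
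\[
\cZ'(0)=\int\phi^0e^h\varrho(z-z_1)\,dz\le Ce^{h(t,z_1)}\big(\phi^0[t,z_1/2]+e^{-z_1/2}\big).
\]
The two bounds imply \eqref{phi0}.

\emph{Step 2: proof of \eqref{a1} and \eqref{a2}.} We may restart at any time, so it is enough to prove \eqref{a1} at $t=0$ and \eqref{a2} for $s=0$, with $X(0)=0$. Let $\zeta^0=g\phi^0$. By \eqref{glow} and \eqref{phi0}, $\zeta^0\ge c_B\tau^{-N}$ on $\Sigma_B$. Take $\kappa=2N+4$. By \eqref{bar}, $\rho+A(1-1/\tau)\zeta^0$ is a supersolution of \eqref{lin} for large $A$. Its integral against $\psi$ increases in time. At $t=L$, we have $\int\rho\psi\le C\tau^{(1-\kappa)/2}\le C\int\zeta^0\psi$. Since $\int\zeta^0\psi$ is constant, we deduce that, at $t=0$,
\[
\int\rho\psi\,dx\le C\int g\beta\psi\,dx.
\]
By \eqref{g}, $g\beta/\rho\to0$ as $|x|\to\infty$, uniformly over admissible data. The tails on the right can therefore be absorbed on the left. By \eqref{logd}, both integrals are comparable to $\Psi(0)$, and $\psi(0,x)\le C\Psi(0)/\rho(0,x)$. This is \eqref{a1}. Undoing the normalization, we also have
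\begin{equation}\label{Z0}
e^{X(0)}\Psi(0)\asymp\int g\beta\psi(0,\cdot)\,dx=\int\phi^0d\mu_t.
\end{equation}
Together with \eqref{phi0}, this gives \eqref{a2}.

\emph{Step 3: proof of \eqref{a3}.} By \eqref{logd}, we may assume that $y$ is large. Let $\theta=\min(c_1y,L-t)$, with $c_1$ small. On $[t,t+\theta]$, the front moves by at most $y/4$, and $\Psi\le Cy^N\Psi(t)$ by \eqref{a2} and \eqref{bram}. With $H_\theta$ the heat kernel, Duhamel's formula reads
\[
\psi(t,\cdot)=H_\theta*\psi(t+\theta,\cdot)+\int_0^\theta H_\sigma*(V\psi)(t+\sigma,\cdot)\,d\sigma.
\]
Within distance $y/2$ of $x$, we have $|V|\le Ce^{-cy}$, and beyond that distance the kernels are exponentially small. By \eqref{a1}, the integral and its derivative are $O(e^{-cy}\Psi(t))$ at $x$.

Suppose that $\theta=c_1y$. Then $|H_\theta'(\xi)|\le Cy^{-1/4}H_\theta(\xi)$ for $|\xi|\le y^{3/4}$. By \eqref{a1}, the remaining $\xi$ contribute $O(e^{-c\sqrt y}\Psi(t))$. If instead $\theta=L-t$, the derivative of the first term is $2H_\theta*u_x(L,\cdot)=O(e^{-cy})$, while $1=\Psi(L)\le Cy^N\Psi(t)$. In both cases, \eqref{a3} follows.
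\end{proof}

\subsection{The end of the proof}

Take $z_1=0$. We show that, for large $\lambda$,
\begin{equation}\label{goal}
\int_0^L\!\!\int\phi_x^2g|\psi_x|\,dx\,dt\le C\lambda^{-c}\,\Pi.
\end{equation}
All quantities refer to $u^\lambda$. Since $\phi[0,0]\ge c$, we have $\Pi\ge ce^{X(0)}\Psi(0)$. By \eqref{a2},
\begin{equation}\label{wall}
e^{X(t)}\Psi(t)\le C(2+t)^N\Pi.
\end{equation}
Let $\ell_0=\lambda^\vartheta$, with a small $\vartheta>0$, and $R(t)=\max(t,\ell_0)^{1/4}$. We split the integral into three parts.

\medskip\noindent\textbf{Far from the front: $|z|\ge R(t)$.} Ahead of the front, we use \eqref{a3}, \eqref{energy} and \eqref{g}. Behind it, \eqref{g}, \eqref{logd} and \eqref{a1} give $g|\psi_x|\le Ce^{y/2}e^{X(t)}\Psi(t)$. By \eqref{wall}, this part is at most
\[
C\ell_0^{-1/16}\Pi+C\Pi\int_0^\infty(2+t)^Ne^{-c\sqrt{R(t)}}dt\le C\ell_0^{-1/16}\Pi.
\]

\noindent\textbf{Near the front, early times: $|z|\le R(t)$, $t\le\ell_0$.} As $1-\phi\ge0$ and $|\phi_{xx}|\le C$, we have $\phi_x^2\le C(1-\phi)$. For $z\ge0$, \eqref{near1} and \eqref{bram} give $(1-\phi)g\le C\lambda^{-1}\ell_0^Ne^{X(t)}$. For $z\le0$, monotonicity gives $1-\phi\le1-\phi[t,0]\le C\lambda^{-1}\ell_0^N$. By \eqref{logd}, \eqref{a1} and \eqref{wall}, this part is at most $C\lambda^{-1}\ell_0^N\Pi$. We fix $\vartheta=1/(2N)$, with this last $N$.

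\medskip\noindent\textbf{Near the front, late times: $|z|\le R(t)$, $t\ge\ell_0$.} Consider $t\in[\ell,\min(2\ell,L)]$, where $\ell=2^k\ell_0$. Put $\delta=C\ell^{-\alpha}$, with a large $C$, and
\[
b(t)=\Big(\min_{\ell\le s\le t}\phi[s,0]-\frac\delta2\Big)_+.
\]
The function $b$ is Lipschitz and nonincreasing. By Proposition~\ref{p.osc}, $b\le\phi\le b+\delta$ for $|z|\le R(t)$. Let $F$ be the $C^1$ function that vanishes on $\R_-$ and has $F''=\one_{[0,\delta]}$. Then
\[
\frac d{dt}\int F(\phi-b)\,d\mu_t=-\int F''(\phi-b)\phi_x^2\,d\mu_t+|b'|\int F'(\phi-b)\,d\mu_t.
\]
We have $0\le F(\phi-b)\le\delta\phi$ and $F'(\phi-b)\le\delta\phi/(b+\delta)$. Integration over the time interval gives
\[
\iint_{|z|\le R(t)}\phi_x^2\,d\mu_t\,dt\le\delta\Pi\Big(1+\int_0^1\frac{db}{b+\delta}\Big)\le C\ell^{-\alpha/2}\Pi.
\]
We sum over $k$ and use \eqref{logd}. This completes the proof of \eqref{goal}.

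\medskip
By \eqref{second}, \eqref{rough} and \eqref{goal}, $\int_0^\infty|(\log\cZ')'|\,d\lambda\le C$. Therefore,
\[
\cZ'(0)\asymp\lim_{\lambda\to\infty}\frac{\cZ(\lambda)}\lambda.
\]
By dominated convergence, the limit is the value of $\int e^xu^2(L,x)dx$ for the steep data $h(0,\cdot)+\log\beta$. By Lemma~\ref{l.basic}, it is comparable to $e^{X(0)}Z_{0,L}$. By \eqref{Z0}, $\cZ'(0)\asymp e^{X(0)}\Psi(0)$, where $X$ and $\Psi$ now refer to $u$. Thus $\Psi(0)\asymp Z_{0,L}$. Restarting at time $t$ gives $\Psi(t)\asymp Z_{t,L}$. Theorem~\ref{t.resp} follows from \eqref{logd} and \eqref{a1}. \qed

\section{Proofs of the oscillation bounds}\label{s.osc}

Let $Y_\sigma$, $\sigma\le t$, be the diffusion that runs backward in time from $(t,x)$ with generator $\partial_x^2+2(g_x/g)\partial_x$. It is analogous to the ancestral lineage behind the inside dynamics of \cite{GGHR}. We write $\mathbf P$ and $\mathbf E$ for its law, and $z_\sigma$ for its level. Bounded solutions of \eqref{L} satisfy $\phi(t,x)=\mathbf E\phi(\sigma,Y_\sigma)$. If $\Gamma$ is the fundamental solution of \eqref{lin}, the density of $Y_\sigma$ is
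\begin{equation}\label{dens}
\Gamma(\sigma,\cdot\,;t,x)\,g(\sigma,\cdot)/g(t,x).
\end{equation}
If the initial level is $z$, then
\begin{equation}\label{mom}
\mathbf Ee^{-z_\sigma}\le C+Ce^{-z-c(t-\sigma)},\qquad\mathbf E(z_\sigma)_+^2\le C(1+z_+^2+t-\sigma).
\end{equation}
To see this, note that $\cL(J(u)/|u_x|)=(J'f-Jf_u-J''u_x^2)/|u_x|$ for any smooth $J$. With $J=u$, we find that $W=u/|u_x|\asymp1+e^{-z}$ satisfies $\cL W\ge cW-C$. This gives the first bound. With $J=uv^2$, $v=-\log u$, the numerator equals
\[
u\big[-2v+(2v-2)(u_x/u)^2+O(uv^2)\big]\qquad\text{for small }u.
\]
Admissibility gives $|u_x|/u\ge1-C/v$, so $\cL(Wv^2)\ge-CW$. This gives the second bound for $z\ge0$. The case $z<0$ follows by monotonicity in the starting point.

\subsection{Contraction on one scale}

The difficulty is that the drift in \eqref{L} is arbitrary near the front, and the lineage might be trapped there. We rule this out by using that $g$ nearly solves the heat equation ahead of the front.

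\begin{lem}\label{l.one}
There are $\eps>0$ and $\ell_*$ with the following property. Let $\ell\ge\ell_*$, and let $0\le\phi\le1$ be a solution of \eqref{L} on $[-9\ell,0]$ that is nondecreasing in $x$. Then $\phi[0,\sqrt\ell]-\phi[0,-\sqrt\ell]\le1-\eps$.
\end{lem}

\begin{proof}
\emph{Step 1: a mass bound.} Run a Brownian motion with generator $\partial_x^2$ forward in time, and kill it when $z\le z_0$. From a level $z\le j$, it is killed within time $j^2$ with probability at least $c$, because of \eqref{bram}. It thus spends an expected time at most $Cj^2$ in $\{z\le j\}$. The expectation of $\int|V|dt$ is at most $C\sum_{j\ge z_0}j^2e^{-j}$, and we fix $z_0\ge1$ so that this is at most $1/2$. By Khasminskii's lemma, the expectation of $\exp\int|V|dt$ is at most $2$. Hence, \eqref{lin} with a zero boundary condition at $z=z_0$ at most doubles the $L^1$ norm.

\emph{Step 2: the front is nearly at rest.} Suppose that the conclusion fails. Then $\phi[0,-\sqrt\ell]\le\eps$ and $\phi[0,\sqrt\ell]\ge1-\eps$. By \eqref{mom} and the boundedness of the drift, the lineage from the first point has $\mathbf P(z_\sigma\ge z_0)\ge c$ for $\sigma\le-\ell$. Applying \eqref{mom} also to the second point, we get, for a large fixed $B$,
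\begin{equation}\label{two}
\phi[\sigma,z_0]\le C\eps,\qquad\phi[\sigma,B\sqrt\ell]\ge\tfrac12,\qquad-9\ell\le\sigma\le-\ell.
\end{equation}
We assume that $C\eps\le1/8$. No constant below depends on $\eps$.

Let $I(\sigma')=\{x:B\sqrt\ell\le z(\sigma',x)\le2B\sqrt\ell\}$, and $-9\ell\le\sigma<\sigma'\le-\ell$. Choose $B'$ so that lineages from $I(\sigma')$ have $\mathbf P(z_\sigma>B'\sqrt\ell)\le1/8$. Stop them when they reach the level $z_0$. By \eqref{two}, the paths that are not stopped by time $\sigma$ and have $z_\sigma\le B'\sqrt\ell$ contribute at least $1/4$ to $\phi$. We multiply by $g(\sigma',\cdot)$, integrate, and use \eqref{dens} and Step 1:
\begin{equation}\label{mass}
\int_{I(\sigma')}g(\sigma',x)\,dx\le8\int_{z_0\le z\le B'\sqrt\ell}(\phi g)(\sigma,x)\,dx.
\end{equation}
Take $\sigma'=-\ell$. By \eqref{glow}, the left side is at least $c\ell^{-N}e^{X(s)}$ for every $s\in[-9\ell,-2\ell]$. By \eqref{g}, the right side is at most $C\ell^Ne^{X(\sigma)}$. After a translation, we therefore have $|X|\le C\log\ell$ on $[-9\ell,-2\ell]$.

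Set $R=\log^2\ell$. On this time interval, $|V|\le\ell^{-2}$ for $x\ge R$. In that region, each nonnegative solution of \eqref{lin}, or of its adjoint, is within a factor $2$ of the solution of the heat equation with the same data. We will use the Poisson kernel of the half-line,
\[
\mathcal H(s,y)=(4\pi)^{-1/2}y\,s^{-3/2}e^{-y^2/4s},\qquad y=x-R.
\]

\emph{Step 3: an upper bound on $g$ at most times.} Define $A$ by $A\sqrt\ell=\int_{I(-2\ell)}g(-2\ell,x)\,dx$. There is a point $x_*\asymp\sqrt\ell$ with $g(-2\ell,x_*)\le CA$. Let $b(\sigma)=g(\sigma,R)\one_{[-9\ell,-3\ell]}(\sigma)$. The Poisson formula at $(-2\ell,x_*)$ gives $\int b\le CA\ell$.

Fix $C_1$ so that $z\le B'\sqrt\ell$ implies $x\le C_1\sqrt\ell$, and let $\sigma\in[-8\ell,-4\ell]$. With $\mathcal M$ the Hardy-Littlewood maximal operator,
\[
g(\sigma,x)\le CA+C\mathcal Mb(\sigma),\qquad R\le x\le C_1\sqrt\ell.
\]
Indeed, the Dirichlet kernel from time $-9\ell$ to $(\sigma,x)$ is at most $C$ times the one to $(-2\ell,x_*)$. Moreover, $\mathcal H(\cdot,y)$ has the decreasing majorant $C\min(y^{-2},ys^{-3/2})$, whose integral is bounded. For $x\le R$, \eqref{g} and \eqref{glow} give $g(\sigma,x)\le CR^Ne^{X(\sigma)}\le R^Cb(\sigma+R^2)$. By the weak $L^1$ bound for $\mathcal M$ and Markov's inequality,
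\begin{equation}\label{good}
g(\sigma,x)\le CA\ \text{ for }R\le x\le C_1\sqrt\ell,\qquad g(\sigma,x)\le R^CA\ \text{ for }x\le R,
\end{equation}
for all $\sigma\in[-8\ell,-4\ell]$ outside a set of measure $\ell/2$. Call these times good.

Pick a good time $\sigma_0\in[-8\ell,-7\ell]$. By \eqref{mass} with $\sigma'=-2\ell$ and \eqref{good}, for a small $c_1$,
\begin{equation}\label{bulk}
\int_{c_1\sqrt\ell}^{C_1\sqrt\ell}(\phi g)(\sigma_0,x)\,dx\ge\frac{A\sqrt\ell}{16}.
\end{equation}

\emph{Step 4: the lineage from the front escapes.} Start the lineage at time $-4\ell$ and level $0$, and write its density as $gk$. By \eqref{dens}, $k$ solves the adjoint equation and vanishes for $x\ge R$ at time $-4\ell$. Let $Q=\int_{-6\ell}^{-4\ell}k(\sigma,R)\,d\sigma$. The Poisson formula gives
\begin{equation}\label{k}
\int_{-5\ell}^{-4\ell}\!\!\int_R^\infty k\,dx\,d\sigma\le C\sqrt\ell\,Q,\qquad
k(\sigma_0,x)\ge\frac{cQ}\ell\ \text{ for }c_1\sqrt\ell\le x\le C_1\sqrt\ell.
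\end{equation}
By \eqref{mom}, there is $C_0$ such that $\mathbf P(-C_0\le z_\sigma\le B'\sqrt\ell)\ge1/2$. We claim that, for $\sigma\in[-5\ell,-4\ell]$,
\begin{equation}\label{layer}
\int_{z\ge-C_0,\ x\le R}k(\sigma,x)\,dx\le R^Ck(\sigma-R^2,R).
\end{equation}
It suffices to show that $\Gamma(\sigma-R^2,R;\sigma,x)\ge R^{-C}$ for these $x$. By \eqref{bram}, during $[\sigma-R^2,\sigma]$ we have $|V|\le R^{-2}$ to the right of $x_1=X(\sigma)+C\log R$. At time $R^2-\log R$, the Dirichlet heat kernel on $(x_1,\infty)$ from $R$ to the interval $\max(x,x_1)+[1,2]$ is at least $cR^{-2}$. In the remaining time $\log R$, we travel a distance $O(\log R)$ with $V\ge-C$, at the cost of a factor $R^{-C}$. This proves \eqref{layer}.

Now integrate the inequality $\mathbf P(-C_0\le z_\sigma\le B'\sqrt\ell)\ge1/2$ over the good times in $[-5\ell,-4\ell]$. By \eqref{good}, \eqref{k} and \eqref{layer},
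\[
\ell/4\le CA\sqrt\ell\,Q+R^CAQ.
\]
Thus $Q\ge c\sqrt\ell/A$ for large $\ell$. By \eqref{bulk} and \eqref{k},
\[
\phi[-4\ell,0]=\int(\phi gk)(\sigma_0,x)\,dx\ge c.
\]
For small $\eps$, this contradicts \eqref{two}.
\end{proof}

\subsection{The proof of Proposition~\ref{p.osc}}

The transition density of a one-dimensional diffusion is totally positive \cite{KM}. In particular, the difference of the densities from two starting points changes sign once. The difference of $\phi$ at these points is therefore extremal when the data are the indicator of a half-line. So we may assume that $\phi$ is nondecreasing, and also that $t$ is large.

Let $\ell_k=4\sqrt t\,M^{2k}$, with $M\ge4$, and let $n$ be the last index with $\ell_n\le t$. For $k<n$, set
\[
\Omega_k=\sup_{t-\ell_k\le s\le t}\ \osc_{|z|\le\sqrt{\ell_k}}\phi[s,z],
\]
and set $\Omega_k=1$ for $k\ge n$. Given $k<n$ and $s\in[t-\ell_k,t]$, truncate $\phi(s-9\ell_k,\cdot)$ at its values at $z=\pm\sqrt{\ell_{k+1}}$. We apply Lemma~\ref{l.one} to the truncation, and \eqref{mom} to the remainder:
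\[
\Omega_k\le(1-\eps)\Omega_{k+1}+C\sum_{j\ge1}M^{-2j}\Omega_{k+j+1}.
\]
For large $M$, downward induction gives $\Omega_k\le(1-\eps/2)^{n-k}$. Since $n\ge c\log t$, the first claim follows.

If $\phi$ is nonincreasing, then $\phi[t,0]\le\phi[s,-2s^{1/4}]+\mathbf P(z_s<-2s^{1/4})$. The second claim follows from the first and \eqref{mom}. \qed

\subsection{The proof of Theorem~\ref{t.rate}}

Normalize $X_1(0)=X_2(0)=0$, and take the initial data $e^{h^\lambda}=e^{h_1}+\lambda e^{h_2}$. They are admissible uniformly in $\lambda$. The function $\phi^\lambda=\lambda\partial_\lambda h^\lambda$ solves \eqref{L} and lies in $[0,1]$. For $t\ge2$ and $|z|\le\log t$, \eqref{crude}, \eqref{g} and \eqref{bram} give $\phi^\lambda\le C\lambda t^N$ and, by symmetry, $1-\phi^\lambda\le C\lambda^{-1}t^N$. With Proposition~\ref{p.osc},
\[
\osc_{|z|\le\log t}(h_2-h_1)(t,z)\le C\int_0^\infty\min\big(\lambda t^N,t^{-\alpha},\lambda^{-1}t^N\big)\frac{d\lambda}\lambda\le Ct^{-\alpha}\log t.
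\]
The remaining levels are within $1/t$ of $0$ or $1$, and $|\partial_xu_i|\le C$. The theorem follows, with a smaller $\alpha$. \qed

\section{The general case}\label{s.gen}

Theorems~\ref{t.resp} and~\ref{t.rate} were proved for all nonlinearities in \eqref{f}. The same is nearly true of Theorem~\ref{t.main}. Let $r(a,u)>0$ be smooth on $\R\times[0,1]$, with
\[
r(a,0)=1,\qquad\partial_ar\ge0,\qquad\partial_ar(a,\cdot)\not\equiv0\ \text{ for each }a.
\]

\begin{thm}\label{t.gen}
Let $T>0$, and let $\omega_k$ be bounded i.i.d.\ random variables with positive variance. Consider \eqref{rde} with
\[
f(t,u)=u(1-u)\,r(\chi+\omega_k,u),\qquad kT\le t<(k+1)T.
\]
The speed $c_*(\chi)$ exists almost surely. It is deterministic, continuous and nondecreasing. If $c_*(\chi_1)=2<c_*(\chi_2)$ for some $\chi_1,\chi_2$, then (i)--(iii) of Theorem~\ref{t.main} hold with $\chi_c=\max\{\chi:c_*(\chi)=2\}$.
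\end{thm}

\begin{proof}
We use $Z_{iT,jT}$ in place of $Z_{i,j}$, with $a_k=\chi+\omega_k$ and $\chi$ in a compact interval. Apart from the location of $\chi_c$, the form \eqref{HR} entered Section~\ref{s.deduce} only through Lemma~\ref{l.renew}.

We have $0\le\partial_af\le Cu^2$. By compactness, $\partial_af\ge c$ on some subinterval of $[c,1-c]$ of length $c$. Duhamel's formula and Theorem~\ref{t.resp} thus give \eqref{der}. To obtain \eqref{ren}, we replace the choice $a_k=0$ by the Fisher-KPP nonlinearity $\underline f$ of Section~\ref{s.resp}. We restore $f$ on each time interval along the segment from $\underline f$ to $f$. This segment stays in the class \eqref{f}, with a larger $K$, and $f-\underline f\asymp u^2(1-u)$. The proof of Lemma~\ref{l.renew} therefore applies. The rest of Section~\ref{s.deduce} is unchanged, except that $c_*-2$ is replaced by $T(c_*-2)$.
\end{proof}

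\end{document}
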